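# On singular isoperimetric regions in convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that convexity of the container does not prevent singularities in the relative isoperimetric problem. In every sufficiently large even dimension we construct a smooth, uniformly convex body that contains the vertex of the Simons cone and whose only isoperimetric regions of half volume are the two sides of that cone. In odd dimensions the same holds for the cylinder over the cone. This disproves the regularity conjecture of Sternberg and Zumbrun, even for global minimizers. The minimality comes with a quadratic stability estimate.

## 1. Introduction

This paper concerns the regularity of the solutions of
$$
\min\{P(F;\Omega)\,:\,F\subset\Omega,\ |F|=V\},\tag{1.1}
$$
where $\Omega\subset\mathbb R^n$ is a bounded open convex set, $0<V<|\Omega|$, and $P(F;\Omega)$ is the perimeter of $F$ in $\Omega$. The solutions are called *isoperimetric regions*. They describe the limits of minimizers of the Cahn–Hilliard energy [14, 16]. For $V=|\Omega|/2$ they also attain the Cheeger constant of $\Omega$.

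Inside $\Omega$, the boundary of an isoperimetric region is smooth outside a closed set of dimension at most $n-8$ [12]. For the Plateau problem this bound is attained by the Simons cone [7]. In a convex container, however, stability is a much stronger constraint. Sternberg and Zumbrun showed that it forces the interface to be connected in strictly convex domains [18], and they studied its effect on singularities in the ball [17]. They were led to the following conjecture (see [19], and the discussion in [13]).

**Conjecture.** *In a convex domain, the interface of a volume-constrained local minimizer of the perimeter is smooth, in every dimension.*

Wang and Xia [20] proved the conjecture for the ball. Sternberg and Zumbrun [19] then showed that the Simons cone is a local minimizer in certain *nonconvex* domains arbitrarily close to the ball. Niu [15] constructed singular isoperimetric regions in closed Riemannian manifolds. Jerison [13] proposed stronger conjectures on the shape of the interface in convex bodies. To our knowledge, no singular local minimizer in a convex domain was known.

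We prove that the conjecture is false (Theorem 4.6). For every large $m$ there is a smooth, uniformly convex body $\Omega\subset\mathbb R^{2m+2}$, with $0\in\Omega$, for which (1.1) with $V=|\Omega|/2$ has exactly two solutions. They are
$$
\Omega\cap\{|x'|>|x''|\}\quad\text{and}\quad\Omega\cap\{|x'|<|x''|\},\qquad (x',x'')\in\mathbb R^{m+1}\times\mathbb R^{m+1}.
$$
Near the origin the interface is a cone over $S^m\times S^m$, so it is not even a topological manifold.

The proof borrows the idea of a penalization from a scheme used by Cristoferi [8] for the Ohta–Kawasaki functional, and resembles that scheme in its use of a dilation. There, a dilation turns the problem into a small perturbation of a strictly stable one. A quadratic minimality estimate in the spirit of [1] is proved for a penalized functional, uniformly along the family, and the penalization is removed at the end. Here, a dilation in one direction makes the cone a small perturbation of a hyperplane in the part of $\Omega$ that carries almost all the volume. We call this part the *bulk*. The compactness arguments of [1, 8] are not available, since the interface is singular and the estimates must be uniform in the dimension.

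We first construct $\Omega$ (Proposition 4.1). Its boundary meets the cone orthogonally, and its bulk is far from the vertex and is widest in the direction normal to the cone.

We then prove the penalized estimate in the bulk (Proposition 4.2), by a slicing argument modelled on Bobkov's functional isoperimetric inequality [4] and on [5].

Outside the bulk we use a sub-calibration (Proposition 4.5), obtained by modifying that of De Philippis and Paolini [9]. This region has exponentially small volume, which allows us to remove the penalization. The idea that a region of negligible volume in a high-dimensional convex body can host unexpected behavior comes from de Dios Pont's counterexample to the hot spots conjecture [10].

We do not compute how large $m$ must be. The least dimension in which the conjecture fails remains unknown.

## 2. Preliminaries

The letters $c,C$ denote positive constants that depend neither on $m$ nor on the competitor $F$. For functions of bounded variation we refer to [2].

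### 2.1. The Simons cone

Let $n=2m+2$. Write $x=(\xi,\tau,y,z)\in\mathbb R\times\mathbb R\times\mathbb R^m\times\mathbb R^m$ and $w=(y,z)$, and set
$$
q(w):=\tfrac12(|y|^2-|z|^2),\qquad Q(x):=\xi\tau+q(w),\qquad \mathcal C:=\{Q=0\}.
$$
If $x'=(\frac{\tau+\xi}{\sqrt2},y)$ and $x''=(\frac{\tau-\xi}{\sqrt2},z)$, then $2Q=|x'|^2-|x''|^2$. Thus $\mathcal C$ is the Simons cone. We have $\nabla Q=(\tau,\xi,y,-z)$ and $|\nabla Q|=|x|$. Since $\Delta Q=0$ and $D^2Q[\nabla Q,\nabla Q]=2Q$, the cone has zero mean curvature for every $m\ge1$.

The flow of $\nabla Q$ is $\varphi_\theta(x',x'')=(e^\theta x',e^{-\theta}x'')$, and it preserves volume. The isometry $\sigma(\xi,\tau,y,z):=(-\xi,\tau,z,y)$ satisfies $Q\circ\sigma=-Q$.

**Definition 2.1.** A function is *biradial* if it is a smooth function of $(\xi,\tau,|y|^2,|z|^2)$ whose expression does not depend on $m$. A map or vector field is biradial if it has the form $(A_1,A_2,A_3y,A_4z)$ with biradial $A_i$. A biradial function $f$ is *adapted* if $f\circ\sigma=f$ and $\nabla f\cdot\nabla Q=0$ on $\mathcal C$.

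A smooth function of adapted functions is adapted.

**Remark 2.2.** We will use three elementary facts.

(a) After rotations in $y$ and in $z$, any three vectors lie in the subspace corresponding to $m=3$. Hence bounds on the first two derivatives of a biradial object, and positivity of a Hessian, hold for all $m\geq 3$ once they hold for $m=3$.

(b) For a biradial field $A$,
$$
\operatorname{div}A=\operatorname{div}^{(1)}A+(m-1)(A_3+A_4),\tag{2.1}
$$
where $\operatorname{div}^{(1)}A$ is the divergence of the corresponding field for $m=1$, evaluated at $(\xi,\tau,|y|,|z|)$.

(c) A biradial function that vanishes on $\mathcal C$ is bounded by $C|Q|$ on compact subsets of its domain that do not contain the origin. This is because $\nabla Q\neq0$ there.

**Lemma 2.3.** *The following functions are adapted, the last one on $\{(\xi,w)\ne0\}$:*
$$
\rho^2:=2\xi^2+|w|^2,\qquad \tau^2-\xi^2,\qquad \Psi:=\frac{\tau|w|^2-\xi q}{(\xi^2+|w|^2)^{3/2}} .
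$$

*Proof.* All three are invariant under $\sigma$. The operator $\mathcal D:=\nabla Q\cdot\nabla$ satisfies $\mathcal D\xi=\tau$, $\mathcal D\tau=\xi$, $\mathcal D|w|^2=4q$ and $\mathcal Dq=|w|^2$. Hence $\mathcal D\rho^2=4Q$ and $\mathcal D(\tau^2-\xi^2)=0$.

Moreover $\mathcal D(\tau|w|^2-\xi q)=3\tau q$. On $\mathcal C$ we have $\mathcal D(\xi^2+|w|^2)=2q$ and $\tau|w|^2-\xi q=\tau(\xi^2+|w|^2)$. Therefore $\mathcal D\Psi=0$ on $\mathcal C$. ∎

The function $\Psi$ is odd in $(\xi,\tau)$. It will allow us to move the bulk away from the vertex.

### 2.2. A chart along the cone

For $s\in\mathbb R$, $t>0$ and $v=(v',v'')\in\mathbb R^m\times\mathbb R^m$ define
$$
p:=\Big(-\frac{q(v)}t,\,t,\,v\Big)\in\mathcal C,\qquad \theta:=\frac{st}{|p|^2},\qquad \Theta(s,t,v):=\varphi_\theta(p).
$$

**Lemma 2.4.** *The map $\Theta$ is biradial and has the following properties.*

1. *It has Jacobian $1$, and $Q\circ\Theta=\frac12|p|^2\sinh2\theta$.*
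2. *We have $\partial_s\Theta=t|p|^{-2}\nabla Q(\Theta)$ and $|\partial_s\Theta|^2=t^2|p|^{-2}\cosh2\theta$. For $s=0$, the vector $\partial_s\Theta$ is orthogonal to the other partial derivatives.*
3. *We have $\Theta(s,t,v)=(s,t,v)+t^{-1}G(s,v,t^{-1})$, with $G$ smooth up to $t^{-1}=0$.*
4. *Where $\Theta$ is used as a chart, the functions $s^2$, $t$ and $|v|^2$ are adapted.*

*Proof.* The map $(t,v)\mapsto p$ parametrizes a graph over the $(\tau,w)$-variables, whose normal with first component $1$ is $\nabla Q(p)/t$. Since $\det\varphi_\theta=1$, the map $(\theta,t,v)\mapsto\varphi_\theta(p)$ has Jacobian $|p|^2/t$. The substitution $\theta=st/|p|^2$ turns it into $1$. The remaining formulas in (1) and (2) follow from $|p'|=|p''|$.

For (3), write
$$
\Theta=\Big(t\sinh\theta-\frac qt\cosh\theta,\ \ t\cosh\theta-\frac qt\sinh\theta,\ \ e^\theta v',\ \ e^{-\theta}v''\Big),\qquad \theta=\frac st\Big(1+\frac{|v|^2}{t^2}+\frac{q^2}{t^4}\Big)^{-1}.
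$$
Finally, in the chart $\sigma$ acts as $(s,t,v',v'')\mapsto(-s,t,v'',v')$, and $\nabla Q\cdot\nabla$ is a multiple of $\partial_s$. This gives (4). ∎

### 2.3. Results about Cheeger constants

Let $\mu$ be a probability measure with a positive continuous density on a convex open set. Its *Cheeger constant* $h(\mu)$ is the largest $h$ such that
$$
P_\mu(A)\ge h\min\{\mu(A),1-\mu(A)\}
$$
for all sets $A$, where $P_\mu$ is the relative perimeter weighted by the density. We recall three facts.

* If $\mu$ has an even log-concave density $\varpi$ on an interval, then $h(\mu)=2\varpi(0)$ [3].
* If $\mu$ is uniform on the unit ball $B^k$, then $h(\mu)=2|B^{k-1}|/|B^k|\ge\sqrt{2k/\pi}$ [6].
* For a product of at most three measures, $h\ge\frac14\min_i h(\mu_i)$. To see this, apply the inequality $\int|f-\int f|\,d\mu_i\le \frac 2{h(\mu_i)}\int|\nabla f|\,d\mu_i$ in one variable at a time. See [5] for the general statement.

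## 3. A penalized isoperimetric inequality

In this section we treat a product space in which one direction is much wider than the others. We begin with a single fiber.

**Lemma 3.1.** *Let $\chi:(-1,1)\to\{-1,1\}$ have finitely many jumps, and set*
$$
\pi(\chi):=\sum_{\text{jumps }r}(1-r^2),\qquad f:=\frac12\int_{-1}^1\chi\,dr,\qquad g:=\int_{-1}^1r\chi\,dr .
$$
*Then $\pi(\chi)\ge1+\frac13(1-|g|)-100f^2$.*

*Proof.* The right-hand side is negative if $|f|>1/8$, so we assume $|f|\le1/8$. Changing the sign of $\chi$ if needed, we also assume $g\ge0$. Let $\pi^+$ and $\pi^-$ be the contributions of the upward and of the downward jumps. An integration by parts gives $g=\pi^+-\pi^-$.

Let $A:=\{\chi=1\}$, so that $|A|=1+f$. Let $I$ be the measure of $\{(r,r')\in A\times A^c: r<r'\}$. Integrating the identity $1-r=|A\cap(r,1)|+|A^c\cap(r,1)|$ over $A$, we find
$$
g=1-f^2-2I .
$$
In particular $I\le1/2$.

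Each pair counted by $I$ encloses a downward jump. The pairs that enclose a given point $r_0$ have measure
$$
|A\cap(-1,r_0)|\,|A^c\cap(r_0,1)|\le\min\{\tfrac12,\tfrac98(1-|r_0|)\}\le\tfrac34(1-r_0^2).
$$
For the last inequality, distinguish the cases $|r_0|\le\frac12$ and $|r_0|\ge\frac12$. Thus $I\le\frac34\pi^-$, and
$$
\pi(\chi)=g+2\pi^-\ge g+\tfrac43(1-f^2-g)=1+\tfrac13(1-g)-\tfrac43f^2 .\qquad∎
$$

We now fix the following data.

* A bounded convex open set $B$, and a probability measure $\mu$ on $B$ with a bounded positive continuous density, also denoted by $\mu$.
* A continuous function $J:B\to[1,2]$.
* A bounded, positive, even, continuous probability density $\varpi$ on $(-\delta,\delta)$. We set $r(s):=2\int_0^s\varpi$.
* A positive continuous function $a$ on $(-\delta,\delta)$.

For $\chi\in BV((-\delta,\delta)\times B;\{-1,1\})$, write $D\chi=(\nu_s,\nu_b)|D\chi|$ and define
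$$
\mathcal A(\chi):=\frac12\int\sqrt{a^2J^2\nu_s^2+\tfrac19|\nu_b|^2}\ \varpi\mu\ d|D\chi|,
$$
$$
\bar f:=\iint\chi\,\varpi\,ds\,d\mu,\qquad \bar g:=2\iint r\chi\,\varpi\,ds\,d\mu .
$$

**Proposition 3.2.** *Assume that $a\varpi\ge\varpi(0)(1-r^2)$ and $h(\mu)\ge15000\,\varpi(0)$. Then*
$$
\mathcal A(\chi)+200\,\varpi(0)\bar f^{\,2}\ \ge\ \varpi(0)\Big[\int_BJ\,d\mu+\frac16(1-|\bar g|)\Big].
$$

*Proof.* Let $\pi(b),f(b),g(b)$ be the quantities of Lemma 3.1 for the slice $\chi(\cdot,b)$, viewed as a function of $r$. The functions $f$ and $g$ belong to $BV(B)$, take values in $[-1,1]$, and have $\mu$-means $\bar f$ and $\bar g$. Let $f_0,g_0$ be medians of $f,g$, and set
$$
S_f:=\int(f-f_0)^2d\mu,\qquad S_g:=\int(g-g_0)^2d\mu .
$$
Define $d:=\frac12\max\{|f-f_0|,|g-g_0|\}$ at the points where both approximate limits exist, using those limits, and $d:=1$ elsewhere.

Since $0\le d\le1$, we have $\sqrt{X^2+Y^2}\ge(1-d^2)|X|+d|Y|$. By slicing and by the first assumption,
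$$
\mathcal A(\chi)\ge\varpi(0)\int(1-d^2)J\pi\,d\mu+\frac16\int d\;\mathrm d\Lambda,\tag{3.1}
$$
where $\Lambda$ is the projection onto $B$ of the measure $\varpi\mu|D_b\chi|$. Notice that $\Lambda\ge\mu|Df|$ and $\Lambda\ge\frac12\mu|Dg|$.

For $k\in[-1,1]$, on the essential boundary of $\{f>k\}$ we have $d\ge\frac12|k-f_0|$. The coarea formula then gives
$$
\int d\;\mu\,\mathrm d|Df|\ge\frac12\int_{-1}^1|k-f_0|\,P_\mu(\{f>k\})\,dk\ge\frac{h(\mu)}4S_f .
$$
The same holds for $g$. So the last term of (3.1) is at least
$$
\tfrac1{72}h(\mu)(S_f+S_g)\ge202\,\varpi(0)(S_f+S_g).
$$

The lower bound in Lemma 3.1 never exceeds $4/3$, and $\int f^2d\mu\le\bar f^{\,2}+S_f$. Hence
$$
\int(1-d^2)J\pi\,d\mu\ge\int J\,d\mu+\frac13\int(1-|g|)\,d\mu-200\bar f^{\,2}-201(S_f+S_g).
$$
We conclude by observing that
$$
1-|\bar g|\le1-\bar g^2\le\int(1-g^2)\,d\mu+S_g\le2\int(1-|g|)\,d\mu+S_g .\qquad∎
$$

## 4. Results

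From now on $\lambda:=10^{-10}$.

### 4.1. The convex body

**Proposition 4.1.** *There are constants $\tau_*>0$, $R\in(1,\frac{11}{10})$ and $\delta_0>0$, independent of $m$, and an adapted function $\Phi$ with positive definite Hessian on a solid ellipsoid $\mathcal E$, with the following properties.*

1. *The set $\Omega:=\{x\in\mathcal E:\Phi(x)<0\}$ contains the origin, and $\overline\Omega\subset\operatorname{int}\mathcal E$.*
2. *The map $\Theta$ is a chart on the part of $\mathcal E$ where $|s|,|t-\tau_*|\le\delta_0$. There, $\|D\Theta-\mathrm{Id}\|\le\frac1{10}$ and $1\le|p|/t\le2$, and $\Omega$ is given by*
$$
|v|<\mathcal R(s,t):=R\exp\Big(-\frac{\lambda s^2+(t-\tau_*)^2}2\Big).
$$
*Near the corresponding part of $\partial\Omega$ we have $\Phi=\Phi^\sharp:=|v|^2-\mathcal R^2$.*

*Proof.* By Remark 2.2(a), it is enough to choose the parameters for $m=3$.

*Step 1: a shifted ellipsoid.* Fix a smooth $\beta:\mathbb R\to[0,1]$ with $\beta=0$ on $(-\infty,\frac14]$ and $\beta=1$ on $[\frac12,\infty)$. In the variables $(\xi,T,w)$, let $\mathcal E:=\{\rho^2+T^2\le2\}$ and
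$$
\Phi_0(\xi,T,w):=\rho^2+T^2-1-2\varepsilon\,\beta(\rho^2)\,\frac{\rho\,T|w|^2}{(\xi^2+|w|^2)^{3/2}} .
$$
Fix $\varepsilon>0$ so small that $D^2\Phi_0\ge\mathrm{Id}$ on $\mathcal E$ and $|\Phi_0-(\rho^2+T^2-1)|\le\frac1{100}$ on $\mathcal E$. We also require $\varepsilon\le\frac1{10}$, and we set $R^2:=1+\varepsilon^2$. For $|w|^2\ge\frac12$,
$$
\Phi_0=|w|^2-R^2+(T-\varepsilon)^2+O(\xi^2).\tag{4.1}
$$

*Step 2: the dilation.* Let $L$ be large, and set $T=\tau/L$ and $\tau_*:=\varepsilon L$. By Lemma 2.3, the function
$$
\Phi_1:=\rho^2+L^{-2}(\tau^2-\xi^2)-1-2\varepsilon L^{-1}\beta(\rho^2)\,\rho\,\Psi
$$
is adapted. In the variables $(\xi,T,w)$, it converges to $\Phi_0$ in $C^2(\mathcal E)$ as $L\to\infty$.

Consider the box $\{|s|<3,\ |v|<3,\ \frac\varepsilon4<\frac tL<4\varepsilon\}$. By Lemma 2.4(3), on this box $\Theta$ differs from the identity by $O(1/L)$ in $C^2$. The same is true of the rescaled map $(s,t/L,v)\mapsto(\xi,T,w)$. So for large $L$, the map $\Theta$ is a chart whose image contains $\mathcal E\cap\{\frac\varepsilon2\le T\le2\varepsilon\}$.

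Take a cutoff function $\gamma$ supported in $(\frac34\varepsilon,\frac54\varepsilon)$ and equal to $1$ near $\varepsilon$. Set
$$
\Phi_2:=\big(1-\gamma(t/L)\big)\Phi_1+\gamma(t/L)\,\Phi_0(s,t/L,v),
$$
with $\Phi_2:=\Phi_1$ outside the chart. This function is adapted by Lemma 2.4(4). It also converges to $\Phi_0$ in $C^2(\mathcal E)$ in the variables $(\xi,T,w)$. Convexity is affine invariant, so $D^2\Phi_2>0$ on $\mathcal E$ for large $L$.

Let $\ell:=(s^2+(t-\tau_*)^2)^{1/2}$. On $\{\ell=0\}$, the Hessian of $\Phi^\sharp$ with respect to $(s,t,v)$ is at least $2\lambda\,\mathrm{Id}$. Its Hessian with respect to $x$ is therefore at least $(2\lambda-O(1/L))\,\mathrm{Id}$. We fix $L$ so large that this is positive, that the bounds on $D\Theta$ and $|p|/t$ in (2) hold, and that $|\Phi_2-\Phi_0|\le\frac1{100}$.

*Step 3: the shape of the bulk.* Let $H:=\Phi^\sharp-\Phi_2$. By (4.1), we have $H=O(\ell^2)$ and $\nabla H=O(\ell)$ where $|v|^2\ge\frac12$ and $\ell$ is small. For large $N$, define
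$$
\psi:=\beta\Big(\frac{-\log\ell}{4N}\Big)\,\beta\big(|v|^2-\tfrac14\big),\qquad \Phi:=\Phi_2+\psi H .
$$
The function $\psi$ is adapted and vanishes unless $\ell\le e^{-N}$ and $|v|^2\ge\frac12$. The first two derivatives of its first factor are $O(1/(N\ell))$ and $O(1/(N\ell^2))$. Hence, on the support of $\psi$,
$$
D^2\Phi=(1-\psi)D^2\Phi_2+\psi D^2\Phi^\sharp+O(1/N).
$$
Thus $D^2\Phi>0$ on $\mathcal E$ for large $N$.

We have $\Phi(0)<0$ and $\Phi>0$ on $\partial\mathcal E$, which gives (1). If $\ell\le e^{-2N}$, then $\Phi=\Phi^\sharp$ where $|v|^2\ge\frac34$, and both functions are negative where $|v|^2\le\frac34$. This gives (2) with $\delta_0=\frac12e^{-2N}$. ∎

The body $\Omega$ is smooth and its boundary has positive principal curvatures. It is invariant under $\sigma$, so the set
$$
E:=\Omega\cap\{Q>0\}
$$
has volume $|\Omega|/2$. For a continuous weight $\zeta\ge0$ we write $P_\zeta(F):=\int_\Omega\zeta\,d|D\mathbf 1_F|$.

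### 4.2. Uniform minimality in the bulk

For $0<\delta<\delta_0$, let $\zeta_0$ be a smooth, even, log-concave function. We require it to equal $1$ on $[-\frac\delta2,\frac\delta2]$ and to be positive exactly on $(-\delta,\delta)$. Define the adapted cutoff
$$
\zeta:=\zeta_0(s)\,\zeta_0(t-\tau_*),
$$
extended by zero, and set $\mathcal V:=\int_\Omega\zeta\,dx$.

**Proposition 4.2.** *There is $\delta>0$ such that the following holds for all large $m$. Let $F\subset\Omega$ have finite perimeter, and let $\chi:=2\cdot\mathbf 1_F-1$. After replacing $F$ by $\Omega\setminus F$ if necessary,*
$$
P_\zeta(F)+\frac{C\sqrt m}{\mathcal V}\Big(\int_\Omega\zeta\chi\,dx\Big)^2\ \ge\ P_\zeta(E)+c\sqrt m\int_{F\triangle E}\zeta|Q|\,dx .\tag{4.2}
$$

*Proof.* *Step 1: product coordinates.* Let $B:=(\tau_*-\delta,\tau_*+\delta)\times B^{2m}$, with points $b=(t,\omega)$, and set
$$
\Xi(s,b):=\Theta\big(s,t,\mathcal R(s,t)\omega\big).
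$$
This map sends $(-\delta,\delta)\times B$ onto $\Omega\cap\{\zeta>0\}$, and $\|D\Xi\|\le2$ for small $\delta$. Since $\Theta$ has Jacobian $1$, in these coordinates
$$
\zeta\,dx=\mathcal V\,\varpi(s)\,ds\,d\mu(b).
$$
Here $\varpi$ and $\mu$ are the probability densities proportional to $\zeta_0(s)e^{-m\lambda s^2}$ and to $\zeta_0(t-\tau_*)e^{-m(t-\tau_*)^2}$.

For large $m$,
$$
\sqrt{m\lambda/\pi}\le\varpi(0)\le\sqrt{m\lambda}.
$$
By Section 2.3, $h(\mu)\ge\frac14\sqrt m$. Hence $h(\mu)\ge15000\,\varpi(0)$.

Let $J(b):=|\partial_s\Xi(0,b)|^{-1}=|p|/t\in[1,2]$. Since $\partial_s\mathcal R=O(s)$, Lemma 2.4(2) yields
$$
|\partial_s\Xi|^2=J^{-2}+O(s^2),\qquad (\partial_b\Xi)^{\mathsf T}\partial_s\Xi=O(s).
$$
Given a vector $\nu$, let $\nu^\parallel$ and $\nu^\perp$ be its components parallel and orthogonal to $\partial_s\Xi$. Then $|(\partial_b\Xi)^{\mathsf T}\nu|\le2|\nu^\perp|+C|s||\nu^\parallel|$. It follows that, for small $|s|$,
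$$
|\nu|^2\ge(1-C_1s^2)^2J^2(\partial_s\Xi\cdot\nu)^2+\tfrac19|(\partial_b\Xi)^{\mathsf T}\nu|^2,
$$
with $C_1$ independent of $m$ and $\delta$. With $a(s):=1-C_1s^2$, we obtain
$$
P_\zeta(F)\ge\mathcal V\,\mathcal A(\chi\circ\Xi),\qquad P_\zeta(E)=\mathcal V\,\varpi(0)\int_BJ\,d\mu .\tag{4.3}
$$

*Step 2: the fiber inequality.* We claim that $a\varpi\ge\varpi(0)(1-r^2)$.

Consider the function $k\mapsto e^{k^2}(1-\operatorname{erf}(k)^2)$. It is smaller than $1$ for $k>0$, as one sees by comparing the Gaussian measures of a square and of its inscribed disc. It equals $1-(\frac4\pi-1)k^2+O(k^4)$ near $0$, and it tends to $0$ at infinity. So for some absolute constant $c_*\in(0,\frac12)$,
$$
1-\operatorname{erf}(k)^2\le e^{-k^2}\big(1-c_*\min\{k^2,1\}\big).
$$
We now fix $\delta$ so that also $C_1\delta^2\le c_*$.

Let $0\le s\le\delta/2$ and $k:=\sqrt{m\lambda}\,s$. Then $\varpi(s)=\varpi(0)e^{-k^2}$ and $r(s)\ge\operatorname{erf}(k)$. The claim follows as soon as $c_*m\lambda\ge C_1$.

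Let $\delta/2\le s<\delta$. Since $\zeta_0$ is nonincreasing on $[0,\delta]$,
$$
\varpi(0)(1-r^2)\le4\varpi(0)\int_s^\delta\varpi\le\frac{4\varpi(0)}{m\lambda\delta}\,\varpi(s)\le\frac12\varpi(s)
$$
for large $m$. The claim follows again, because $a\ge\frac12$.

*Step 3: conclusion.* Replacing $F$ by its complement changes the sign of $\bar g$, so we may assume $\bar g\ge0$. The functions $Q$, $s$ and $r$ have the same sign. Therefore
$$
\bar f=\frac1{\mathcal V}\int_\Omega\zeta\chi\,dx,\qquad 1-\bar g=\frac4{\mathcal V}\int_{F\triangle E}\zeta|r|\,dx .
$$
The function $r$ is concave on $[0,\delta]$ and $r(\delta)=1$, so $|r|\ge|s|/\delta\ge c|Q|$. Now (4.2) follows from (4.3) and Proposition 3.2. ∎

The constant $\delta$ and the cutoff $\zeta$ are fixed from now on.

### 4.3. Minimality away from the bulk

Define
$$
\Phi_*:=y\cdot\nabla_y\Phi-z\cdot\nabla_z\Phi,\qquad \Gamma:=\Phi_\xi^2+\Phi_\tau^2+\Phi_*^2,
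$$
$$
\Sigma_*:=\{\xi=0,\ \tau=\tau_*,\ |y|=|z|=R/\sqrt2\}\subset\partial\Omega .
$$
Notice that $\zeta=1$ in a neighborhood of $\Sigma_*$.

**Lemma 4.3.** *We have $\Gamma>0$ on $\partial\Omega\setminus\Sigma_*$, and $|y||z|<R^2/2$ on $\overline\Omega\setminus\Sigma_*$.*

*Proof.* We may take $m=1$ and consider only points with $y,z\ge0$. Suppose that $\Gamma(x)=0$ at some $x\in\partial\Omega$. Then
$$
y\Phi_y=z\Phi_z=\tfrac12x\cdot\nabla\Phi>0,
$$
because $0\in\Omega$. In particular $y,z>0$.

For any other point $x_1\in\overline\Omega$, strict convexity gives $(x_1-x)\cdot\nabla\Phi(x)<0$. This reads $y_1/y+z_1/z<2$, and so $y_1z_1<yz$. Thus $x$ is the unique maximum point of $yz$ in $\overline\Omega$, and there is at most one such $x$.

At the point of $\Sigma_*$ we have $\theta=0$, $t=\tau_*$ and $y=z$. Hence
$$
\nabla\Phi=\nabla|v|^2=\nabla(e^{-2\theta}y^2+e^{2\theta}z^2)=(0,0,2y,2z),
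$$
and $\Gamma$ vanishes there. ∎

**Lemma 4.4.** *There is $\kappa_0\in(0,1)$ such that, for every measurable $D\subset\Omega$,*
$$
\Big(\int_D(1-\zeta)\,dx\Big)^2\le C\kappa_0^m\,\mathcal V\int_D|Q|\,dx .
$$

*Proof.* By Lemma 4.3, there are $M_1<M_2<R^2/2$ such that $|y||z|\le M_1$ on $\Omega\cap\{\zeta<1\}$. In the four variables $(\xi,\tau,|y|,|z|)$, Lebesgue measure has density $|S^{m-1}|^2(|y||z|)^{m-1}$. A fixed open set of these variables lies in $\Omega\cap\{\zeta=1,\ |y||z|>M_2\}$. Hence
$$
\mathcal V\ge c\,|S^{m-1}|^2M_2^{m-1}.
$$

For $m=1$, the part of $\{|Q|\le\eta\}$ in a fixed ball has measure at most $C\eta$, as one sees in polar coordinates for $x'$ and $x''$. With $\kappa_0:=M_1/M_2$, we obtain for every $\eta>0$
$$
\int_D(1-\zeta)\,dx\le C\kappa_0^m\,\mathcal V\,\eta+\frac1\eta\int_D|Q|\,dx .
$$
It remains to optimize in $\eta$. ∎

**Proposition 4.5.** *For all large $m$ and every $F\subset\Omega$ of finite perimeter,*
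$$
P_{1-\zeta}(F)\ge P_{1-\zeta}(E)+\int_{F\triangle E}\big(c\,m(1-\zeta)-C\big)|Q|\,dx .\tag{4.4}
$$

*Proof.* *Step 1: the vector field.* For a constant $K>0$ to be chosen, define the biradial fields
$$
U:=(\Phi_\xi,\Phi_\tau,\Phi_*y,-\Phi_*z),\qquad Y:=\frac{2x}{|x|^2}-KU,
$$
$$
Z:=\frac{\nabla Q+QY}{M},\qquad M:=\Big(|\nabla Q+QY|^2+\frac{Q^2}{|x|^2}\Big)^{1/2}.
$$
Away from the origin, $M>0$ and $Z$ is smooth. Moreover $|Z|\le1$, and $Z=\nabla Q/|\nabla Q|$ on $\mathcal C$. The field of [9] is the direction of $\nabla Q+QY$ when $K=0$.

*Step 2: the sign on the boundary.* We have $U\cdot\nabla\Phi=\Gamma$. Since $\Phi$ is adapted, Remark 2.2(c) gives $|\nabla Q\cdot\nabla\Phi|\le C|Q|$ on $\partial\Omega$. Thus, on $\partial\Omega$,
$$
\operatorname{sgn}(Q)\,Z\cdot\nabla\Phi\le\frac{|Q|}M\Big(C+\frac{2x\cdot\nabla\Phi}{|x|^2}-K\Gamma\Big).\tag{4.5}
$$
By Lemma 4.3, $\Gamma\ge c$ on $\partial\Omega\cap\{\zeta<1\}$. We fix $K$, independent of $m$, so that the right-hand side of (4.5) is nonpositive there.

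*Step 3: the sign of the divergence.* The field $U$ does not contribute to the numerator of $Z_3+Z_4$. By (2.1),
$$
\operatorname{div}Z=\operatorname{div}^{(1)}Z+(m-1)\frac{4Q}{|x|^2M}.
$$
On $\mathcal C$, the field $Z$ is the unit normal and $|Z|$ attains its maximum. Hence $\operatorname{div}^{(1)}Z$ equals, on $\mathcal C$, the mean curvature of the cone in $\mathbb R^4$, which is zero. We claim that on $\overline\Omega\setminus\{0\}$
$$
c|x|\le M\le C|x|,\qquad |\operatorname{div}^{(1)}Z|\le C\frac{|Q|}{|x|^3}.\tag{4.6}
$$
Away from the origin this follows from Remark 2.2(c). Near the origin, observe that $Z(\eta x)$ and $M(\eta x)/\eta$ are given by the formulas of Step 1 with $U$ replaced by $\eta U(\eta\,\cdot)$. For $0\le\eta\le\eta_0$ these form a compact family of smooth objects on $\{\frac12\le|x|\le2\}$. So (4.6) follows by scaling.

Since $\Omega$ is bounded, we obtain $\operatorname{sgn}(Q)\operatorname{div}Z\ge c\,m|Q|$ for large $m$. The function $\zeta$ is adapted and vanishes near the origin, so $|\nabla\zeta\cdot Z|\le C|Q|$. Therefore $W:=(1-\zeta)Z$ satisfies
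$$
\operatorname{sgn}(Q)\operatorname{div}W\ge\big(c\,m(1-\zeta)-C\big)|Q| .\tag{4.7}
$$

*Step 4: integration by parts.* The field $W$ is bounded and $\operatorname{div}W$ is integrable, so the origin does not contribute to the Gauss–Green formula. We have
$$
\int_\Omega W\cdot D\mathbf 1_F\le P_{1-\zeta}(F),
$$
with equality for $F=E$. Also $\mathbf 1_F-\mathbf 1_E=-\operatorname{sgn}(Q)\mathbf 1_{F\triangle E}$. Denoting by $\nu_\Omega$ the outer normal, and using the trace of $\mathbf 1_{F\triangle E}$ on $\partial\Omega$, we get
$$
P_{1-\zeta}(F)-P_{1-\zeta}(E)\ge\int_{F\triangle E}\operatorname{sgn}(Q)\operatorname{div}W\,dx-\int_{\partial\Omega}\mathbf 1_{F\triangle E}\operatorname{sgn}(Q)\,W\cdot\nu_\Omega\,d\mathcal H^{n-1}.
$$
The conclusion follows from Step 2 and (4.7). ∎

### 4.4. Singular isoperimetric regions

We can now prove the main result.

**Theorem 4.6.** *There is $m_0$ such that the following holds for every $m\ge m_0$ and for both $n=2m+2$ and $n=2m+3$.*

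*There is a bounded convex open set $\Omega\subset\mathbb R^n$, containing the origin, whose boundary is smooth and has positive principal curvatures, such that*
$$
E:=\Omega\cap\big\{x_1^2+\dots+x_{m+1}^2>x_{m+2}^2+\dots+x_{2m+2}^2\big\}
$$
*has volume $|\Omega|/2$ and satisfies*
$$
P(F;\Omega)\ge P(E;\Omega)+c_n\min\big\{|F\triangle E|,\ |F\triangle(\Omega\setminus E)|\big\}^2\tag{4.8}
$$
*for every $F\subset\Omega$ with $|F|=|\Omega|/2$. Here $c_n>0$ does not depend on $F$.*

*In particular, up to null sets, $E$ and $\Omega\setminus E$ are the only isoperimetric regions of half volume, and their boundary is singular at the origin.*

*Proof.* *Step 1: even dimensions.* We use the coordinates $(\xi,\tau,y,z)$ and the body of Proposition 4.1. Let $F$ have finite perimeter and volume $|\Omega|/2$. Passing to the complement does not affect (4.8), so we may assume that (4.2) holds for $F$. Set $D:=F\triangle E$.

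We first remove the penalization. The volume constraint gives $\int_\Omega\chi=0$, and the symmetry $\sigma$ gives $\int_\Omega(1-\zeta)\operatorname{sgn}(Q)=0$. Hence
$$
\Big|\int_\Omega\zeta\chi\,dx\Big|=\Big|\int_\Omega(1-\zeta)(\chi-\operatorname{sgn}Q)\,dx\Big|\le2\int_D(1-\zeta)\,dx .
$$
By Lemma 4.4, the penalization in (4.2) is at most $C\sqrt m\,\kappa_0^m\int_D|Q|$. Adding (4.2) and (4.4), we obtain
$$
P(F;\Omega)-P(E;\Omega)\ge\int_D\Big(c\sqrt m\,\zeta+c\,m(1-\zeta)-C-C\sqrt m\,\kappa_0^m\Big)|Q|\,dx .
$$
For large $m$ the bracket is at least $1$.

Finally, $|\Omega\cap\{|Q|\le\eta\}|\le C_n\eta$ for all $\eta>0$. As in Lemma 4.4, this gives $|D|^2\le4C_n\int_D|Q|$, and (4.8) follows.

*Step 2: odd dimensions.* Add a real coordinate $\kappa$, on which $\sigma$ and $\Theta$ act as the identity and on which biradial objects may depend. The function $Q$ is unchanged, and $x$ still denotes the first $2m+2$ coordinates. We make the following changes.

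* In Proposition 4.1, add $\kappa^2$ to $\Phi_0$, to $\Phi_1$, to $\ell^2$ and to the quadratic form defining $\mathcal E$. Multiply $\mathcal R$ by $e^{-\kappa^2/2}$. The proof is the same.
* Multiply $\zeta$ by $\zeta_0(\kappa)$, and include $\kappa$ among the variables $b$. The measure $\mu$ is then a product of three factors, so the bound $h(\mu)\ge\frac14\sqrt m$ and Proposition 4.2 remain valid.
* Give $U$ the additional component $\Phi_\kappa$, add $\Phi_\kappa^2$ to $\Gamma$, and impose $\kappa=0$ in $\Sigma_*$. Lemmas 4.3 and 4.4 hold with the same proofs.

The only new point is that the singular line $\{x=0\}$ meets $\partial\Omega$. Near this line,
$$
\Phi=\rho^2+L^{-2}(\tau^2-\xi^2)+\kappa^2-1 .
$$
So $\nabla Q\cdot\nabla\Phi=4Q$ and $x\cdot\nabla\Phi=O(|x|^2)$ there, and $K$ can be chosen in (4.5) as before. The bounds (4.6) follow by scaling around the points of the line, which range over a compact set. The line has codimension at least two, so it does not contribute to the Gauss–Green formula. Thus Proposition 4.5 holds, and Step 1 applies. ∎

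We end with two consequences for the problems mentioned in the introduction.

**Corollary 4.7.** *Let $\Omega$ and $E$ be as in Theorem 4.6.*

1. *The set $E$ minimizes the Cheeger quotient $P(F;\Omega)/\min\{|F|,|\Omega\setminus F|\}$.*
2. *Let $u_\eta$ be a global minimizer of*
$$
\int_\Omega\Big(\eta|\nabla u|^2+\frac1\eta(1-u^2)^2\Big)dx\qquad\text{subject to }\int_\Omega u\,dx=0 .
$$
*Then the $L^1$ distance from $u_\eta$ to the pair $\pm(\mathbf 1_E-\mathbf 1_{\Omega\setminus E})$ tends to $0$ as $\eta\to0$.*

*Proof.* The minimum in (1.1) is a concave function of $V$ for a smooth convex domain [18], and it is symmetric about $|\Omega|/2$. So the Cheeger quotient is minimized at half volume, which proves (1).

By [14, 16], the family $(u_\eta)$ is precompact in $L^1$, and each limit point has the form $\mathbf 1_F-\mathbf 1_{\Omega\setminus F}$, where $F$ solves (1.1) with $V=|\Omega|/2$. Theorem 4.6 identifies $F$, which proves (2). ∎

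**Remark 4.8.** The construction requires the bulk to lie far from the vertex of the cone, and the bodies it produces are not centrally symmetric. It therefore does not decide the conjectures of [13] for symmetric convex bodies. By the regularity theory [11, 12], a counterexample requires $n\ge8$. The dimensions between $8$ and $2m_0+1$ are not covered here.
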